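\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}

\def\QQ{{\bf Q}}
\def\ZZ{{\bf Z}}
\def\CC{{\bf C}}
\def\FF{{\bf F}}
\def\Gm{{\bf G}_{\rm m}}
\def\Ga{{\bf G}_{\rm a}}
\def\Qb{\overline{\bf Q}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\End{\mathrm{End}}
\def\Lie{\mathrm{Lie}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\stmt}[2]{\bigskip\noindent{\bf #1} {\em #2}\bigskip}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\done}{\hfill$\blacksquare$\bigskip}

\begin{document}

\title{$p$-adic regulators for elliptic curves over imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Suppose that $E$ is an elliptic curve over $\QQ$ and that $K$ is an imaginary quadratic field. Complex conjugation $P\mapsto\overline P$ splits $E(K)\otimes\QQ$ into two eigenspaces. Their dimensions $r^+$ and $r^-$ are the ranks over $\QQ$ of $E$ and of its twist by $K$. Fix a prime $p$ and an embedding of $\Qb$ into $\Qb_p$. Let $\log_p$ be the branch of the $p$-adic logarithm with $\log_p p=0$. The following assumption is in force throughout.

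\stmt{Hypothesis O:}{The prime $p$ is odd and $E$ has good ordinary reduction at $p$.}

Mazur and Tate \cite{mt83} attach a symmetric pairing on $E(K)$, the $p$-adic height, to each continuous homomorphism $\lambda$ from the id\`ele class group of $K$ to $\Qb_p$. The pairing is linear in $\lambda$. The $\lambda$'s form a plane, with a basis $\lambda^+,\lambda^-$ given on the units above $p$ by $\lambda^\pm(a)=\log_p a\pm\log_p\overline a$. We thus have a cyclotomic pairing $\la~,~\ra^+$ and an anticyclotomic pairing $\la~,~\ra^-$. They satisfy $\la\overline P,\overline Q\ra^\pm=\pm\la P,Q\ra^\pm$. Hence the two eigenspaces are orthogonal for the first pairing and isotropic for the second. The {\em two-variable $p$-adic regulator} is the binary form
\[
R(s,t)~=~\det\big(\,s\la P_i,P_j\ra^+ + t\la P_i,P_j\ra^-\,\big)~,
\]
where the $P_i$'s are a basis for $E(K)$ modulo torsion. In the conjecture of Mazur and Rubin \cite{mr}, it gives the leading term of the two-variable $p$-adic $L$-function of $E$ over $K$. One would therefore like to know that $R\neq0$.

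More than this is expected. Schneider \cite{sch} conjectured that $R(1,0)\neq0$. Mazur and Rubin conjecture that every coefficient of $R$ is nonzero unless the above symmetry forces it to vanish. We say that $\la~,~\ra^-$ is {\em maximally nondegenerate} if the pairing it defines between the two eigenspaces has rank $\min(r^+,r^-)$. This is predicted by Bertolini and Darmon \cite{bd} and by Mazur and Rubin.

When $E$ has complex multiplication, Bertrand \cite{ber} proved that every point of infinite order in $E(\QQ)$ has nonzero cyclotomic height. Burungale and Disegni \cite{bud} proved generic nonvanishing in families of CM abelian varieties. For other curves, there are Wuthrich's results on variation in families \cite{wut} and there is numerical evidence \cite{mst,shadow}. We know of no published theorem which deduces that $R\ne0$ from the values of $r^\pm$ alone, for a curve of positive rank without complex multiplication. Our main result is of that kind. It imposes no condition on the splitting of $p$, or of the bad primes, in $K$.

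\stmt{Theorem 1.}{(a) Assume that $r^+=r^-=1$ and that $E$ does not have complex multiplication by $K$. Then $R\neq0$.

(b) Assume that $r^+=2$. Among the fields $K$ with $r^-=1$, there are at most ten for which the coefficient of $st^2$ in $R$ vanishes.}

\noindent The case excluded in (a) is covered by Bertrand's theorem. Part (a) says that the height pairing on $E(K)$ is nondegenerate for all but at most two of the $\ZZ_p$-extensions of $K$. In section 5, we use it to find the exact order of vanishing of the characteristic power series of Selmer groups. For the anticyclotomic pairing, we have the following result.

\stmt{Theorem 2.}{(a) Let $m=\min(r^+,r^-)$. If $\max(r^+,r^-)\ge m(m+1)$, then $\la~,~\ra^-$ is maximally nondegenerate.

(b) If $r^+=1$, then $\la~,~\ra^-$ is maximally nondegenerate for every $K$, with at most one exception.}

\noindent Part (a) includes the case $(r^+,r^-)=(2,1)$. The null space of the anticyclotomic pairing is then always a line in $E(\QQ)\otimes\QQ_p$, in accordance with the sign conjecture of \cite{mr}. This is the {\em shadow line} computed in \cite{shadow}.
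\medskip

Both theorems come from a transcendence result, which holds for any elliptic curve $E$ over $\Qb$ with good ordinary reduction at the chosen place above $p$. Choose a Weierstrass equation with good reduction there. Let $\omega$ be its invariant differential, let $z=-x/y$, and write $f'$ for $df/\omega$. The sigma function of Mazur and Tate \cite[Theorem 3.1]{mt91} is a power series $\sigma=z+\cdots$ with $p$-adically integral coefficients. It is an odd function on the formal group, and
\begin{equation}\label{sigma}
(\sigma'/\sigma)'+x~\text{ is constant},\qquad
\frac{\sigma(P+Q)\sigma(P-Q)}{\sigma(P)^2\sigma(Q)^2}=x(Q)-x(P)~.
\end{equation}
Let $E_1$ be the group of points in $E(\Qb)$ which reduce to the origin. If $P$, $Q$ and $P+Q$ are nonzero elements of $E_1$, we put
\[
\theta(P,Q)~=~\frac{\sigma(P+Q)}{\sigma(P)\sigma(Q)}~.
\]
Finally, let ${\bf L}$ denote the $\QQ$-vector space $\log_p(\Qb^\times)$.

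\stmt{Theorem 3.}{Let $P_1,\dots,P_m$ and $Q_1,\dots,Q_l$ be two nonempty families in $E_1$, each linearly independent over $\End(E)$, with $P_i+Q_j\ne0$ for all $i,j$. Consider any $m\times l$ matrix whose $(i,j)$ entry is congruent to $\log_p\theta(P_i,Q_j)$ modulo ${\bf L}$. Its rank is at least
\[
\frac{lm-1}{l+m+2}~.
\]}

\noindent For $m=1$ and $l=2$, this says that at least one of $\theta(P,Q_1)$ and $\theta(P,Q_2)$ is transcendental.

The entries of the matrix are values of linear forms on the Lie algebra of an extension $G$ of $E$ by a torus. Without complex multiplication, there is no reason for those forms to have algebraic coefficients. So the $p$-adic analytic subgroup theorem, which is used in \cite{bsw} for logarithms of points, does not apply. Nor does the $p$-adic Schanuel conjecture, whose proof was recently announced by OpenAI (see \cite{ble}), since it concerns the multiplicative group.

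We use instead the fact that the unit root $\alpha$ of Frobenius is algebraic and irrational. The sigma function defines a homomorphism $\rho$ from the formal group of $G$ to the torus, and we consider the equation $\rho(g_2)=\rho(g_1)^\alpha$ in $G\times G$. Its locus is tangent to the algebraic subspace $\{(v,\alpha v)\}$. The main point is that this locus also extends along a {\em complete} curve in the special fiber, the graph of Frobenius. That sharply reduces the number of conditions needed to make a polynomial small on it. The rest of the argument follows Waldschmidt's method for matrices of logarithms \cite{wal81,wal88}. Differentiation in an irrational algebraic direction goes back to Gel'fond and Baker, and to Brumer \cite{bru} for $p$-adic regulators.

Theorem 3 says nothing when $l=m=1$. In particular, we do not prove Schneider's conjecture for curves of rank one over $\QQ$. Remark 4.3 shows where the argument stops.

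\section{Extensions of ordinary elliptic curves}

In sections 2, 3 and 4, the curve $E$ and its equation are defined over a number field $k\subset\Qb$. Let $k_v$ be the closure of $k$ in $\Qb_p$, with ring of integers $\cO$, uniformizer $\varpi$, and residue field $\FF$ of order $q$. Let $\cE$ be the smooth model of $E$ over $\cO$. A subscript $0$ denotes a special fiber and a hat denotes a formal group.

We write $\pi$ for the $q$-power Frobenius endomorphism of an elliptic curve over $\FF$. Let $\alpha\in\ZZ_p^\times$ be the unit root of its characteristic polynomial on $\cE_0$. Then $\alpha$ is an imaginary quadratic number. On any curve isogenous to $\cE_0$ over $\FF$, the map $\pi$ acts as $\alpha$ on the geometric points of $p$-power order. Adjoining $\alpha$ to $k$ does not change $k_v$, and so we assume that $\alpha\in k$.

Let $P_1,\dots,P_m$ be nonzero points in $E(k)\cap E_1$. Recall that extensions of an elliptic curve by $\Gm$ are classified by points of the dual curve, compatibly with base change \cite[\S18]{oort}. The divisors $\Delta_i=(-P_i)-(0)$ thus define an extension
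\[
0\longrightarrow\Gm^m\longrightarrow\cG\longrightarrow\cE\longrightarrow0
\]
over $\cO$, whose generic fiber comes from a group $G$ over $k$. We write $\cG$ additively, but denote translation by $c\in\Gm^m$ by $g\mapsto c\cdot g$. There are rational functions $w_i$ on $G$ such that $w_i(c\cdot g)=c_iw_i(g)$ and the divisor of $w_i$ is the pullback of $\Delta_i$. We scale them so that $zw_i$ has value 1 at the identity. They are then defined over $k$. Since each $P_i$ reduces to the origin, there is a unique splitting $\cG_0=\Gm^m\times\cE_0$.

The following proposition describes the canonical splitting of Mazur and Tate.

\stmt{Proposition 2.1.}{Put $\rho_i(g)=w_i(g)/\theta(P_i,Q)$, where $Q$ is the image of $g$ in $\cE$. Then $\rho=(\rho_1,\dots,\rho_m)$ is a homomorphism $\widehat\cG\to\widehat{\bf G}_{\rm m}^m$ over $\cO$. It is the identity on the torus, and it reduces modulo $\varpi$ to the first projection.}

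\pf We drop the index $i$. Some constant multiple $w^*$ of $w$ has divisor on $\cG$ equal to the pullback of $\Delta$. Since $\sigma/z$ is a unit, $w^*\sigma(Q)/\sigma(Q+P)$ is a unit in the coordinate ring of $\widehat\cG$. Dividing it by its value at the identity gives $\rho$. Hence $\rho$ is integral, and it is clearly the identity on the corresponding factor of the torus. Modulo $\varpi$, we have $\sigma(Q+P)\equiv\sigma(Q)$, and $w^*$ becomes an invertible function on $\cG_0$. That function is a constant multiple of the toric coordinate. This gives the last assertion.

It remains to show that $d\rho/\rho$ is an invariant differential. Let $\omega_G$ be an invariant differential on $G$ which restricts to $dc_i/c_i$ on the torus. Then $dw/w=\omega_G+\phi\,\omega$ for a rational function $\phi$ on $E$. The only poles of $\phi\,\omega$ are simple ones at $-P$ and $0$, with residues $1$ and $-1$. Putting $\zeta=\sigma'/\sigma$, we have
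\[
d\rho/\rho~=~\omega_G+\big(\phi(Q)-\zeta(Q+P)+\zeta(Q)\big)\,\omega~.
\]
By (\ref{sigma}), the expression in parentheses has derivative $\phi'(Q)+x(Q+P)-x(Q)$. This is a rational function without poles, and so it is constant. Consider the involution $Q\mapsto-P-Q$. It preserves the polar parts of $\phi$, so it changes $\phi$ by a constant, which must be zero. It therefore changes the sign of the above derivative. Hence that derivative vanishes, and $d\rho/\rho$ is invariant. \done

Now fix $\nu\ge0$ and vectors $e_1,\dots,e_\nu\in p^2\cO^m$. Put
\[
\iota(\xi)~=~\exp(\xi_1e_1+\cdots+\xi_\nu e_\nu)~,
\]
an $m$-tuple of power series over $\cO$. Let $\cX=\cG\times\cG$ and $\cY=\cG\times\cE\times\Ga^\nu$. Let $B\subset\cY_0$ and $B'\subset\cX_0$ be the images of $\cE_0$ under the maps
\[
x\mapsto\big((1,x),\,\pi x,\,0\big)~,\qquad x\mapsto\big((1,x),\,(1,\pi x)\big)~.
\]
Both are subgroups isomorphic to $\cE_0$. Let $\cJ$ be the ideal of $B$ in $\cY$ and let $Y_N$ be the subscheme defined by $\cJ^N$. Note that $\varpi\in\cJ$.

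\stmt{Proposition 2.2.}{For every $N\ge1$, there is a morphism $f:Y_N\to\cX$ over $\cO$ with the following properties.

(i) It maps $B$ isomorphically onto $B'$.

(ii) Let $A$ be an $\cO/\varpi^N$-algebra. Suppose that $g_1,g_2\in\cG(A)$ and $\xi\in A^\nu$ are all trivial modulo $\varpi$, and that $\rho(g_2)=\rho(g_1)^\alpha\iota(\xi)$. Then $(g_1,g_2)$ lies in $f(Y_N(A))$.}

\noindent For the proof, we need to know that $\rho$ becomes algebraic modulo $\varpi^N$ on an \'etale cover. This idea underlies the construction of $\sigma$ in \cite{mt91}.

\stmt{Lemma 2.3.}{There is an \'etale isogeny $\psi:\cE'\to\cE$ of $p$-power degree and, over $\cO/\varpi^N$, a homomorphism
\[
\tilde\rho:~\cG\times_\cE\cE'\longrightarrow\Gm^m
\]
which is the identity on the torus. Modulo $\varpi$, it is given by the first projection of $\cG_0$. On the formal group, we have $\tilde\rho(g,y)=\rho(g)$.}

\pf Let $\varphi:\cE\to\cE'$ be the quotient by the connected part of $\cE[q^N]$, and let $\psi$ be the dual isogeny. Since $\cE_0$ is ordinary, $\psi\varphi=[q^N]$ and $\psi$ is \'etale. Thus $\psi$ is an isomorphism on formal groups. As $q^NP_i$ is trivial modulo $\varpi^N$, so is $\varphi(P_i)$. The points $\varphi(P_i)$ classify the pullback of $\cG$ by $\psi$, which therefore splits modulo $\varpi^N$. This gives $\tilde\rho$. Its reduction is as stated because splittings over an elliptic curve are unique.

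On the formal group, $\tilde\rho/\rho$ factors through a homomorphism $\chi$ from $\widehat\cE$ to $\widehat{\bf G}_{\rm m}^m$. We have $\chi\equiv1$ modulo $\varpi$ by proposition 2.1. Hence $\chi\circ[p^N]=\chi^{p^N}=1$. Since $[p]$ is faithfully flat on $\widehat\cE$, it follows that $\chi=1$. \done

\noindent{\em Proof of proposition 2.2.} Let $(g_1,x_2,\xi)$ be the tautological point of $\cY$ over $Y_N$, and let $x_1$ be the image of $g_1$ in $\cE$. Pull back $\psi$ by $x_1$. We obtain a finite \'etale cover $Y'\to Y_N$, which is a torsor under $C=\ker(\psi)$, and a point $y_1\in\cE'(Y')$ with $\psi(y_1)=x_1$. Modulo $\cJ$, we have $\psi(\pi y_1)=\pi x_1=x_2$. Since $\psi$ is \'etale and $\cJ$ is nilpotent on $Y'$, there is a unique $y_2\in\cE'(Y')$ such that
\[
\psi(y_2)=x_2~,\qquad y_2\equiv\pi y_1\pmod\cJ~.
\]
Also, $\tilde\rho(g_1,y_1)\equiv1$ modulo $\cJ$, so its $\alpha$-th power is defined by the binomial series. There is a unique $g_2\in\cG(Y')$ lying over $x_2$ with
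\begin{equation}\label{leaf}
\tilde\rho(g_2,y_2)~=~\tilde\rho(g_1,y_1)^\alpha\,\iota(\xi)~.
\end{equation}

We claim that $g_2$ descends to $Y_N$. Replace $y_1$ by $y_1+e$, where $e$ is a section of $C$. Since $\pi$ acts as $\alpha$ on $C_0$, the uniqueness of $y_2$ shows that it is replaced by $y_2+\alpha e$. Both sides of (\ref{leaf}) are then multiplied by $\tilde\rho(0,e)^\alpha$, and so $g_2$ is unchanged. The claim follows by \'etale descent. We put $f=(g_1,g_2)$.

Modulo $\cJ$, equation (\ref{leaf}) says that $g_2=(1,\pi x_1)$. This proves (i). In the situation of (ii), let $x_2$ be the image of $g_2$. The point $(g_1,x_2,\xi)$ sends $\cJ$ into $\varpi A$ and hence belongs to $Y_N(A)$. We may choose $y_1$ in the formal group, and then $y_2$ lies there too. By the lemma, (\ref{leaf}) becomes the equation assumed in (ii). Hence $f(g_1,x_2,\xi)=(g_1,g_2)$. \done

Let $\cL$ be the pullback to $\cX$ of an ample line bundle on $\cE\times\cE$. For $n\ge1$ prime to $p$, let $Z$ be the fiber product of $f:Y_N\to\cX$ and $[n]:\cX\to\cX$. Let $j:Z\to\cX$ be its projection to the source of $[n]$.

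\stmt{Proposition 2.4.}{There is a constant $c$, independent of $n$, $N$ and $D\ge1$, such that
\[
\log\big|H^0(Z,j^*\cL^D)\big|~\le~c\,n^{2m+2}\,D\,N^{m+\nu+2}~.
\]}

\pf Both $B$ and $\cY$ are regular, so $\cJ^i/\cJ^{i+1}$ is the $i$-th symmetric power of $\cJ/\cJ^2$, a bundle of rank $m+\nu+2$. That bundle is an extension of the conormal bundle of $B$ in $\cY_0$ by the trivial line bundle generated by $\varpi$. The conormal bundle is trivial because $B$ is a subgroup. It follows that the structure sheaf of $Y_N$ has a filtration with at most $N^{m+\nu+2}$ graded pieces, each isomorphic to $\cO_B$.

The map $Z\to Y_N$ is finite and \'etale of degree $n^{2m+4}$. So $\cO_Z$ has a similar filtration, whose pieces are the structure sheaf of $[n]^{-1}(B')$. Over $\overline\FF$, this scheme is a disjoint union of $n^{2m+2}$ cosets of $B'$. Each is a curve of genus 1 on which $\cL$ has the same degree $d_0>0$. Each graded piece thus contributes at most $n^{2m+2}d_0D$ to the length of the $\cO$-module $H^0(Z,j^*\cL^D)$. \done

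\noindent{\bf Remark 2.5.} Bounding sections on a formal neighborhood through its conormal bundle is a familiar device in algebraization theorems. (See \cite{bost}.) If we treated the residue discs of the $n$-torsion points separately, we would only get a bound of order $n^{2m+4}N^{m+\nu+3}$. We will take $N$ close to $D$, and so the curve $B$ saves a factor of $n^2$.

\section{Values of the sigma function 1}

This section and the next one are devoted to theorem 3. Here we construct an auxiliary polynomial. Let $\nu$ be the rank of the matrix in that theorem. Write its entries as $\log_p\big(\theta(P_i,Q_j)/\beta_{ij}\big)$ with $\beta_{ij}\in\Qb^\times$. We can multiply $\beta_{ij}$ by a rational power of $p$ and a root of unity so that $\theta(P_i,Q_j)/\beta_{ij}$ is a principal unit. Choose $k$ so that the $P_i$'s, $Q_j$'s and $\beta_{ij}$'s are defined over it.

Let $\gamma_j\in G(k)$ be the point over $Q_j$ with $w_i(\gamma_j)=\beta_{ij}$ for all $i$. It differs from any point of $\widehat\cG(\cO)$ over $Q_j$ by an $m$-tuple of principal units. Hence $\gamma_j\in\widehat\cG(\cO)$ and $\rho_i(\gamma_j)=\beta_{ij}/\theta(P_i,Q_j)$. The vectors $\log_p\rho(\gamma_j)$ therefore span a subspace of $k_v^m$ of dimension $\nu$. We take $e_1,\dots,e_\nu\in p^2\cO^m$ to be a basis of that subspace. After multiplying the $\gamma_j$'s and $Q_j$'s by a power of $p$, we have
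\begin{equation}\label{points}
\rho(\gamma_j)\in\iota\big((\varpi\cO)^\nu\big)\qquad(1\le j\le l)~.
\end{equation}

Let $X=G\times G$, which has dimension $d=2m+2$. Let $\Gamma$ be the group of pairs $(\sum a_j\gamma_j,\sum a_j'\gamma_j)$ with integer coefficients. It is free of rank $2l$. Let $\Gamma(n)$ be the subset in which all coefficients lie between $0$ and $n$. Put
\[
W~=~\{\,(v,\alpha v)~:~v\in\Lie(G)\,\}~\subset~\Lie(X)~.
\]
This subspace is defined over $k$.

We use Serre's compactification $\overline X$ of $X$, obtained by replacing each $\Gm$ with ${\bf P}^1$. (See \cite{ser}.) The action of $X$ and the maps $[n]$ extend to $\overline X$. The boundary divisor $X_\infty$ satisfies $[n]^*X_\infty=nX_\infty$ for $n\ge1$. Choose $\cL$ to come from a sufficiently ample symmetric bundle on $\cE\times\cE$. The pullback of that bundle to $\overline X$, twisted by $X_\infty$, is then very ample. This gives a projective embedding of $\overline X$ over $k$, with coordinates $T_0,\dots,T_M$.

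After scaling, the $T_i$'s are sections of $\cL$ over $\cX$. They have no common zero on the generic fiber, so the subsheaf they generate contains $\varpi^{c_0}\cL$ for some $c_0$. Let $h$ be the absolute logarithmic Weil height for this embedding. All implied constants below are independent of $n$.

\stmt{Proposition 3.1.}{Suppose that $\mu>0$ and $\mu(m-\nu)>2m+2$. Let $n$ be sufficiently large and prime to $p$, and put $D=\lfloor n^\mu\rfloor$. Then there is a homogeneous polynomial $F$ of degree $D$, not identically zero on $X$, which vanishes to order greater than $dD$ along $W$ at every $\gamma\in X(\Qb)$ with $n\gamma\in\Gamma(dn)$.}

\noindent The points $\gamma$ may have large degree, but their heights are small.

\stmt{Lemma 3.2.}{If $n\gamma\in\Gamma(dn)$, then $h(\gamma)=O(1)$.}

\pf Tate's limit argument gives $h=h_1+h_2+O(1)$. Here $h_2$ is a N\'eron--Tate quadratic form on $E\times E$, and $h_1$ is a height for $X_\infty$ satisfying $h_1(nx)=nh_1(x)$. Translation by a fixed point is an automorphism of $\overline X$ which preserves $X_\infty$, and so it changes $h_1$ by a bounded amount. Hence $h_1=O(n)$ and $h_2=O(n^2)$ on $\Gamma(dn)$. Dividing by $n$ and by $n^2$ gives the result. \done

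\noindent{\em Proof of proposition 3.1.} Put $N=\lfloor D(\log D)^2\rfloor$. For some $c_1>0$, there are at least $c_1D^d$ monomials of degree $D$ which are linearly independent on $X$. Their linear combinations with integer coefficients between $0$ and $e^D$ number at least $\exp(c_1D^{2m+3})$. On the other hand, the assumption on $\mu$ gives
\[
n^{2m+2}\,D\,N^{m+\nu+2}~=~o(D^{2m+3})~.
\]
By proposition 2.4, two of these combinations have the same image in $H^0(Z,j^*\cL^D)$. Let $F$ be their difference. It is not identically zero on $X$, its coefficients are integers bounded by $e^D$, and $j^*F=0$.

Let $\partial_0,\dots,\partial_m$ be a basis for $W$ over $k$. These vector fields are regular on $\overline X$. So each $\partial_a(T_b/T_i)$ is given on $\overline X$ by a polynomial in $T_0/T_i,\dots,T_M/T_i$. We multiply the $\partial_a$'s by a fixed integer so that these polynomials have algebraic integers as coefficients. We also arrange that the point
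\[
\epsilon(u)~=~\exp_X(u_0\partial_0+\cdots+u_m\partial_m)
\]
of $\widehat\cX$ has its coordinates in $\varpi\cO[[u]]$.

Suppose that $n\gamma\in\Gamma(dn)$ and that $F$ has order at most $dD$ along $W$ at $\gamma$. Let $k'=k(\gamma)$ and let $(t_0:\cdots:t_M)$ be coordinates for $\gamma$ in $k'$. Choose $i$ with $t_i\ne0$, and a multi-index $\tau$ of least total degree such that
\[
\eta~=~t_i^D\cdot\partial^\tau(F/T_i^D)(\gamma)~\neq~0~.
\]
By Leibniz's rule and the minimality of $|\tau|$, the number $\eta\in k'$ does not depend on $i$. For each place $v'$ of $k'$, choose $i$ so that $|t_i|_{v'}$ is maximal, and put $b_{v'}=|\partial^\tau(F/T_i^D)(\gamma)|_{v'}$. Let $n_{v'}$ be the local degree of $k'/\QQ$ at $v'$ divided by $[k':\QQ]$. The product formula and lemma 3.2 give
\begin{equation}\label{product}
\sum_{v'}n_{v'}\log b_{v'}~=~-D\,h(\gamma)~=~O(D)~.
\end{equation}

We now bound the terms in this sum. In each case, we are evaluating a polynomial with integral coefficients at numbers of absolute value at most 1. Thus $b_{v'}\le1$ if $v'$ is finite. Each differentiation raises the degree of the polynomial by $O(1)$, and multiplies the sum of the absolute values of its coefficients by $O(D)$. Since $|\tau|\le dD$, we get $\log b_{v'}\le O(D\log D)$ if $v'$ is archimedean.

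Suppose next that $v'$ lies over $v$. Let $\cO'$ be the ring of integers in $k'_{v'}$. Since $[n]$ is finite and $n\gamma\in\cX(\cO)$, we have $\gamma\in\cX(\cO')$. Consider the point $\Phi=\gamma+\epsilon(u)$ of $\cX$ over $\cO'[[u]]$. Write
\[
n\Phi~=~n\gamma+\epsilon(nu)~=~(g_1,g_2)~.
\]
This point is trivial modulo $\varpi$. The homomorphism $(g_1,g_2)\mapsto\rho(g_2)\rho(g_1)^{-\alpha}$ has zero derivative on $W$, and so it kills $\epsilon(nu)$. By (\ref{points}), its value at $n\gamma$ is $\iota(\xi)$ for some $\xi\in(\varpi\cO)^\nu$. Apply proposition 2.2(ii) with $A=\cO'[[u]]/\varpi^N$. It shows that $n\Phi$ factors through $f$ modulo $\varpi^N$. Hence $\Phi$ factors through $j$ modulo $\varpi^N$.

Trivialize $\Phi^*\cL$. Since $j^*F=0$, we conclude that $F(\Phi)\in\varpi^N\cO'[[u]]$. For our choice of $i$, the constant term of $T_i(\Phi)$ divides $\varpi^{c_0}$. By the minimality of $|\tau|$, the number $\partial^\tau(F/T_i^D)(\gamma)$ equals $\tau!$ times the coefficient of $u^\tau$ in $F(\Phi)$, divided by the $D$-th power of that constant term. Therefore,
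\[
b_{v'}~\le~|\varpi|_v^{\,N-c_0D}\qquad\text{for every }v'\mid v~.
\]
The sum of the $n_{v'}$'s for $v'\mid v$ is $[k_v:\QQ_p]/[k:\QQ]$, which does not depend on $n$ or $\gamma$. Substituting our bounds into (\ref{product}), we find that $N=O(D\log D)$. This is false for large $n$. \done

\section{Values of the sigma function 2}

We now show that the polynomial $F$ cannot exist if $\mu$ is too small. Put
\[
\mu_0~=~\frac{2l+2m+4}{m+1}~=~2+\frac{2l+2}{m+1}~.
\]

\stmt{Proposition 4.1.}{We have $\mu_0(m-\nu)\le2m+2$.}

\noindent Solving this inequality for $\nu$ gives $\nu\ge(lm-1)/(l+m+2)$, which is theorem 3.

In this section we work over $\CC$, and we regard $\End(E)$ as a subring of $\CC$ through its action on $\Lie(E)$. For a connected algebraic subgroup $H$ of $X$, let $\delta$ be the codimension of $W+\Lie(H)$ in $\Lie(X)$. Thus $0\le\delta\le m+1$. Let $d_1$ and $d_2$ be the dimensions of the toric and abelian parts of $X/H$. The irrationality of $\alpha$ enters through the following lemma.

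\stmt{Lemma 4.2.}{If $\delta\ge1$, then $\Gamma\cap H=0$ and $2l+d_1+2d_2\ge\mu_0\delta$.}

\pf Let $U$ be the space of linear forms $\ell$ on $\Lie(G)$ such that $\ell(v_2)=\alpha\ell(v_1)$ for all $(v_1,v_2)\in\Lie(H)$. It has dimension $\delta$. Restriction to the torus maps $U$ onto a subspace $U'\subset\CC^m$ of dimension at least $\delta-1$.

Let $\Lambda\subset\CC^m\times\CC^m$ be the span of the characters of $\Gm^{2m}$ which are trivial on $H\cap\Gm^{2m}$. It has dimension $d_1$ and is stable under complex conjugation. For $c\in U'$, it contains $(-\alpha c,c)$, and hence also $(-\overline\alpha\,\overline c,\overline c)$. Since $\alpha\neq\overline\alpha$, it follows that $d_1\ge2\dim(U')$.

Let $A_H$ be the image of $H$ in $E\times E$. If $A_H\ne0$, we choose a nonzero homomorphism $(\beta_1,\beta_2):E\to A_H$.

Assume first that $U'\neq0$. We claim that $A_H=0$. Suppose not, and let $(c,c')$ be a character trivial on $H\cap\Gm^{2m}$. The pushout of $X$ by $(c,c')$ is split over $A_H$ by the image of $H$. Its pullback by $(\beta_1,\beta_2)$ is therefore split too. This means that
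\[
\sum_i\,(c_i\widehat\beta_1+c_i'\widehat\beta_2)P_i~=~0~,
\]
where $\widehat\beta$ is the dual of $\beta$. The independence of the $P_i$'s gives $c_i\beta_1+c_i'\beta_2=0$ for all $i$. These linear equations then hold on all of $\Lambda$. Applying them to the two vectors above, with $c\neq0$, we get $\beta_2=\alpha\beta_1=\overline\alpha\beta_1$. So $\beta_1=\beta_2=0$, a contradiction. Thus $A_H=0$. It follows that $\Gamma\cap H=0$ and $d_2=2$. Hence
\[
2l+d_1+2d_2~\ge~2l+2+2\delta~\ge~\mu_0\delta~,
\]
where we have used $\delta\le m+1$.

Assume now that $U'=0$. Then $\delta=1$ and $U$ is spanned by $\omega$. So $\Lie(A_H)$ lies in the line $v_2=\alpha v_1$, and $d_2\ge1$. Since $l,m\ge1$, we have $2l+2\ge\mu_0$, which gives the inequality. If $A_H=0$, then $\Gamma\cap H=0$. Otherwise, $A_H$ is the image of $(\beta_1,\beta_2)$ and $\beta_2=\alpha\beta_1$. Its points satisfy $\beta_2x_1=\beta_1x_2$. If $(\sum a_jQ_j,\sum a_j'Q_j)$ is such a point, then the independence of the $Q_j$'s gives $\alpha a_j=a_j'$ for all $j$. All the coefficients are then zero, and again $\Gamma\cap H=0$. \done

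\noindent{\em Proof of proposition 4.1.} We use the following case of Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{phi}. Let $\Sigma$ be a finite subset of $X$ containing $0$. Suppose that a homogeneous polynomial of degree $D$ is not identically zero on $X$, but vanishes to order greater than $dT$ along $W$ at every sum of $d$ elements of $\Sigma$. Then there is a connected algebraic subgroup $H\neq X$ such that
\[
T^{\,\dim(W/W\cap\Lie(H))}\cdot\big|(\Sigma+H)/H\big|~\le~c_2\,D^{\dim(X/H)}~.
\]
The constant $c_2$ depends only on $X$ and its projective embedding.

If the proposition is false, we can choose $\mu$ with $0<\mu<\mu_0$ and $\mu(m-\nu)>2m+2$. Take $n$, $D$ and $F$ as in proposition 3.1. Apply the zero estimate with $T=D$ and $\Sigma=[n]^{-1}\Gamma(n)$. We obtain a subgroup $H\neq X$ with
\[
\big|(\Sigma+H)/H\big|~\le~c_2\,D^\delta~\le~c_2\,n^{\mu\delta}~.
\]
Since $H$ is divisible, $(\Sigma+H)/H$ is the full inverse image under $[n]$ of the image of $\Gamma(n)$ in $X/H$. The kernel of $[n]$ on $X/H$ has order $n^{d_1+2d_2}\ge n$. If $\delta=0$, we get $n\le c_2$. If $\delta\ge1$, then lemma 4.2 gives $n^{\mu_0\delta}\le c_2n^{\mu\delta}$. Both are impossible for large $n$. \done

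\noindent{\bf Remark 4.3.} If $m=1$ and $\nu=0$, the argument requires $4<\mu<l+3$. For $l=2$, one can take $\mu=9/2$. For $l=1$, the two bounds coincide. That is the case which would give Schneider's conjecture in rank one.

\section{The $p$-adic regulator of an elliptic curve}

We return to a curve $E$ over $\QQ$, and deduce theorems 1 and 2. The heights are given by the following formula of Mazur and Tate. (See \cite[\S2]{mst}.) There is a subgroup of finite index in $E(K)$, consisting of points which reduce to the origin above $p$, whose points $P$ of infinite order satisfy
\[
\la P,P\ra^\pm~=~\lambda^\pm(a_P)~.
\]
Here $a_P$ is an id\`ele whose component in $(K\otimes\QQ_p)^\times$ is $\sigma(P)^2$. Other normalizations differ from this one by a nonzero constant. All of our statements are unaffected if points are replaced by nonzero multiples. We therefore assume that the points below lie in this subgroup, and that $P+Q$ has infinite order whenever $\theta(P,Q)$ occurs.

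\stmt{Proposition 5.1.}{Suppose that $P,Q\in E(K)$ have infinite order, and that $\overline P=\varepsilon P$ and $\overline Q=\varepsilon'Q$ for signs $\varepsilon,\varepsilon'$. Then
\[
\la P,Q\ra^{\varepsilon\varepsilon'}~\equiv~2\log_p\theta(P,Q)\pmod{\bf L}~.
\]}

\pf Any id\`ele $a$ has a power which is the product of an element of $K^\times$ and an id\`ele that is a unit at all finite places. Also, $\lambda^\pm$ is trivial on the units away from $p$ and at infinity. Hence $\lambda^\pm(a)\equiv\log_pa_p\pm\log_p\overline a_p$ modulo ${\bf L}$, where $a_p$ and $\overline a_p$ are the two images in $\Qb_p$ of the component at $p$. Since $\sigma$ has coefficients in $\ZZ_p$, polarizing the above formula gives
\[
\la P,Q\ra^\pm~\equiv~\log_p\theta(P,Q)\pm\log_p\theta(\overline P,\overline Q)\pmod{\bf L}~.
\]
Now $\theta(-P,-Q)=-\theta(P,Q)$. If $\varepsilon\ne\varepsilon'$, then (\ref{sigma}) shows that $\theta(P,Q)\theta(P,-Q)$ is the nonzero algebraic number $x(P)-x(Q)$. In all cases, $\log_p\theta(\overline P,\overline Q)\equiv\varepsilon\varepsilon'\log_p\theta(P,Q)$. \done

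To apply theorem 3 to curves with complex multiplication, we need one more observation.

\stmt{Lemma 5.2.}{Suppose that $Q_1,\dots,Q_l\in E(\Qb)$ are independent over $\ZZ$. Assume either that complex conjugation acts on all of them by the same sign, or that they lie in $E(K)$ and $E$ does not have complex multiplication by $K$. Then they are independent over $\End(E)$.}

\pf We may assume that $\End(E)\ne\ZZ$. In either case, some automorphism of $\Qb$ acts on $\End(E)$ by conjugation and on the $Q_j$'s by a common sign. A relation $\sum\beta_jQ_j=0$ then implies $\sum{\rm Tr}(\beta\beta_j)Q_j=0$ for every $\beta\in\End(E)$. So all of these traces vanish, and each $\beta_j$ is zero. \done

The restriction of $\la~,~\ra^+$ to $E(\QQ)$ does not depend on $K$. Up to a constant, it is the cyclotomic height over $\QQ$.

\stmt{Proposition 5.3.}{If $E(\QQ)$ has rank $r\ge2$, then no point of infinite order in $E(\QQ)$ lies in the kernel of the cyclotomic pairing on $E(\QQ)$. The rank of that pairing is at least $(r-1)/2$.}

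\pf By proposition 5.1 and lemma 5.2, theorem 3 applies to the matrix $\frac12\la P_i,Q_j\ra^+$ for any two independent families in $E(\QQ)$. The choice $(m,l)=(1,2)$ gives the first statement, and $(m,l)=(r,r)$ gives the second. \done

\noindent{\em Proof of theorem 2.} For (a), we may assume that $m\ge1$. Let $l=\max(r^+,r^-)$. Take the $P_i$'s and the $Q_j$'s to be bases for the two eigenspaces. By theorem 3, the matrix $\frac12\la P_i,Q_j\ra^-$ has rank at least $(lm-1)/(l+m+2)$. This exceeds $m-1$ exactly when $l\ge m(m+1)$.

For (b), part (a) leaves only the fields with $r^-=1$. Let $P\in E(\QQ)$ have infinite order. Suppose that two such fields $K_1$ and $K_2$ were exceptions. Let $Q_j\in E(K_j)$ be a point of infinite order with $\overline Q_j=-Q_j$. These two points are independent, since the Galois group acts on them by different characters. The row vector with entries $\frac12\la P,Q_j\ra^-$, computed over $K_j$, would be zero. This contradicts theorem 3 for $(m,l)=(1,2)$. \done

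\noindent{\em Proof of theorem 1.} For (a), let $P$ and $Q$ span the two eigenspaces. Up to a nonzero rational factor,
\[
R(s,t)~=~s^2\,\la P,P\ra^+\la Q,Q\ra^+~-~t^2\,\big(\la P,Q\ra^-\big)^2~.
\]
Suppose that $R=0$. Then $\la P,Q\ra^-=0$. After interchanging $P$ and $Q$ if necessary, we also have $\la P,P\ra^+=0$. By proposition 5.1, both $\log_p\theta(P,P)$ and $\log_p\theta(P,Q)$ lie in ${\bf L}$. But $P$ and $Q$ are independent over $\End(E)$ by lemma 5.2. This contradicts theorem 3 for $(m,l)=(1,2)$.

For (b), fix independent points $P_1,P_2\in E(\QQ)$. For each $K$ with $r^-=1$, let $Q_K$ span the minus eigenspace. Put $b_i=\la P_i,Q_K\ra^-$ and
\[
P_K~=~b_2P_1-b_1P_2~\in~E(\QQ)\otimes\Qb_p~.
\]
Expanding the determinant shows that the coefficient of $st^2$ in $R$ is a nonzero multiple of $\la P_K,P_K\ra^+$. By proposition 5.3, the cyclotomic height is a nonzero quadratic form on the plane $E(\QQ)\otimes\Qb_p$. It therefore has at most two isotropic lines.

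Suppose that $P_K$ lay on the same line for six fields $K$. The six points $Q_K$ are independent over $\ZZ$, and hence over $\End(E)$. The $2\times6$ matrix with entries $\frac12\la P_i,Q_K\ra^-$ would have rank at most 1. However, theorem 3 shows that its rank is at least $11/10$. Thus each isotropic line contains $P_K$ for at most five fields $K$. \done

\noindent{\bf Remark 5.4.} The exception in theorem 2(b) can occur. Suppose that $E$ has complex multiplication by $K$, and let $\beta\neq0$ be an endomorphism with $\widehat\beta=-\beta$. If $P$ spans the plus eigenspace, then $\beta P$ spans the minus eigenspace. Since $\widehat\beta$ is the adjoint of $\beta$ and the pairing is symmetric, we have $\la P,\beta P\ra^-=0$. For such a curve of rank one, the theorem shows that no other field is an exception.
\bigskip

We end with the application to Iwasawa theory. For a $\ZZ_p$-extension $L$ of $K$, let $X_E(L)$ be the Pontryagin dual of the $p$-primary Selmer group of $E$ over $L$.

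\stmt{Proposition 5.5.}{Assume that the complex $L$-functions of $E$ and of its twist by $K$ both have a simple zero at $s=1$, and that $E$ does not have complex multiplication by $K$. Then, for all but finitely many $L$, the Iwasawa module $X_E(L)$ is torsion and its characteristic power series vanishes to order exactly 2 at the trivial character.}

\pf By the theorems of Gross--Zagier \cite{gz} and Kolyvagin \cite{kol}, we have $r^+=r^-=1$, and the $p$-primary part of the Tate--Shafarevich group of $E$ over $K$ is finite. For all but finitely many $L$, the primes above $p$ ramify in $L$ and no prime of bad reduction splits completely. By theorem 1(a), the height pairing attached to $L$ is nondegenerate with at most two further exceptions. It agrees with Schneider's pairing \cite[\S1.11]{mt83}. Under these conditions, the theorem of Schneider \cite[part II]{sch} and Perrin-Riou \cite{pr} asserts that $X_E(L)$ is torsion and that the order of vanishing equals the rank of $E(K)$. \done

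\end{document}
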